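\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{settings}[theorem]{Settings}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
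\title{Limits of $h$-functions and the Kerner--N\'emethi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kerner and N\'emethi conjectured that an isolated complete intersection singularity of dimension $n\geq 3$ and codimension $r$ satisfies $\mu\geq C_{n,r}p_g$, with an explicit and asymptotically optimal constant $C_{n,r}$. We prove this for every $n\geq3$ and every $r$, as soon as $\mu$ exceeds a bound depending only on $n$ and $r$. No homogeneity or non-degeneracy is assumed. We also find the optimal second term of the inequality. For each pair $(n,r)$, finitely many values of $\mu$ remain open. The proof passes to characteristic $p$, bounds $p_g$ by the integral of a convex function over a cube, and lets $p$ tend to infinity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Numerical invariants of complete intersection singularities}
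Let $(X,0)\subset(\mathbb{C}^N,0)$ be an isolated complete intersection singularity (ICIS) of dimension $n$, defined by $r=N-n$ equations. We always assume that $X$ is not smooth. Its Milnor number $\mu$ is the middle Betti number of the Milnor fiber. For $n\geq2$, its geometric genus is the length
$$p_g=\ell(\omega_{X,0}/(\pi_*\omega_Z)_0),$$
where $\pi:Z\to X$ is a resolution. We write $\mu^{(i)}$ for the Milnor number of a general linear section of dimension $i$. Thus $\mu^{(n)}=\mu$ and $\mu^{(0)}=\nu-1$, where $\nu$ is the multiplicity of $X$.

\subsection{Conjectures of Durfee type}
In 1978, Durfee \cite{Dur} conjectured that $\mu\geq6p_g$ for complete intersection surfaces. K.~Saito \cite{Sai} proposed $\mu>(n+1)!\,p_g$ for hypersurfaces of dimension $n\geq2$. Kerner and N\'emethi \cite{KN12} showed that Durfee's inequality fails when $r\geq2$, and they proposed a replacement in higher dimension. Set
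$$C_{n,r}=\binom{n+r-1}{n}\frac{(n+r)!}{r!\,\genfrac{\{}{\}}{0pt}{}{n+r}{r}},\qquad c_{n,r}=\frac1{C_{n,r}},$$
where the braces denote a Stirling number of the second kind. For example, $C_{n,1}=(n+1)!$ and $C_{3,r}=8(r+2)/r$.

\begin{conjecture}[\cite{KN12,KN13}]\label{conj}
Every ICIS of dimension $n\geq3$ in $\mathbb{C}^{n+r}$ satisfies $\mu\geq C_{n,r}\,p_g$.
\end{conjecture}

The constant cannot be increased: it is the limit of $\mu/p_g$ for cones over smooth complete intersections of multidegree $(d,\ldots,d)$ as $d\to\infty$. Kerner and N\'emethi proved the conjecture for homogeneous singularities \cite{KN13}, and for Newton non-degenerate singularities with a large enough Newton diagram \cite{KN17}. Yau and Zhang \cite{YZ} had treated weighted homogeneous hypersurfaces. All these proofs start from combinatorial formulas for $\mu$ and $p_g$. For surfaces there are general inequalities due to Koll\'ar--N\'emethi \cite{KoN} and Enokizono \cite{Eno}, which use methods special to dimension two. Related conjectures for hypersurfaces are studied in \cite{EF24,EF26}.

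\subsection{Main results}
Our first result proves Conjecture \ref{conj} for all large Milnor numbers. Our main concern is the case $r\geq2$, but the proof is uniform in $r$.

\begin{theoremA}[See Theorem \ref{thmA}]
Let $n\geq3$ and $r\geq1$. There are constants $\epsilon,K>0$, depending only on $n$ and $r$, such that every ICIS of dimension $n$ in $\mathbb{C}^{n+r}$ satisfies
$$\mu-C_{n,r}\,p_g\geq\epsilon\sqrt{\mu}-K.$$
In particular, $\mu>C_{n,r}\,p_g$ whenever $\mu>(K/\epsilon)^2$.
\end{theoremA}

This falls short of the full conjecture, because we do not treat the values $\mu\leq(K/\epsilon)^2$. The constants can be read off from the proof, but the resulting bound is large. By finite determinacy, any exceptions for a given pair $(n,r)$ lie in a bounded family.

Theorem A follows from two inequalities. The first is useful when $\mu^{(n-1)}$ is large.

\begin{theoremB}[See Theorem \ref{thmB}]
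Let $n\geq3$ and $\kappa_{n,r}=\frac{N-1}{2}c_{n-1,r}-Nc_{n,r}$. Then $\kappa_{n,r}>0$, and there is a constant $K=K(n,r)$ such that
$$p_g\leq c_{n,r}\,\mu-\kappa_{n,r}\,\mu^{(n-1)}+K\big(\mu^{(n-2)}+\cdots+\mu^{(0)}\big).$$
\end{theoremB}

The coefficient $\kappa_{n,r}$ is optimal, see Remark \ref{sharp}. The second inequality is useful when $\mu^{(n-1)}$ is small compared with $\mu$.

\begin{theoremC}[See Theorem \ref{thmC}]
Let $n\geq3$. There is a constant $\epsilon=\epsilon(n,r)>0$ such that
$$p_g\leq c_{n,r}\big(\mu+\mu^{(n-1)}\big)-\epsilon\,\frac{\mu-\mu^{(n-2)}}{\mu^{(n-1)}+\mu^{(n-2)}}.$$
\end{theoremC}

\subsection{Central object: the adjoint ideal}
For an ideal $T$ and elements $f_1,\ldots,f_r$ of a local ring $R$ of characteristic $p$, Meng \cite{Meng} introduced the multivariate $h$-function
$$h_{R,T,\underline f}(t_1,\ldots,t_r)=\lim_{e\to\infty}p^{-e\dim R}\,\ell\big(R/(T^{[p^e]},f_1^{\lceil p^et_1\rceil},\ldots,f_r^{\lceil p^et_r\rceil})\big).$$
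Following Han and Monsky \cite{HM}, he decomposes quotients by Frobenius powers under the action of the $f_j$. He turns the resulting lengths into integrals, lets $p\to\infty$, and compares the integrals by concavity. Our argument shares with \cite{Meng} the use of Frobenius powers, Jordan blocks and a comparison of integrals, but concerns a question in characteristic zero.

Let $R$ be the local ring of the ambient space, let $\underline f$ be the equations of $X$, and let $T\supset(\underline f)$ be the ideal that corresponds to $\pi_*\omega_Z$. After reduction modulo $p$, flatness of Frobenius gives
$$p_g=h_{R,T,\underline f}(1,\ldots,1).$$
Our equations do not involve separate variables, so the integral formula of \cite{Meng} does not apply. We prove an integral inequality. The ideal $T^{[p]}$ contains many derivatives of $(f_1\cdots f_r)^{p-1}$, and their leading terms are powers of the Jacobian module. This bounds $p_g$ by the integral of a convex function over the cube $[0,1]^r$. The integral of the same function over a simplex computes $\mu+\mu^{(n-1)}$, and the comparison of the two integrals produces the constant $C_{n,r}$.

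The main difficulty is to remove the term $\mu^{(n-1)}$. For this we study the Jordan blocks of a general linear form $z$ on the quotient by the derivatives. We show that they are long enough to allow division by $z^{(N-1)(p-1)/2}$.

Several ingredients have earlier sources. The compatibility of $\pi_*\omega_Z$ with the Cartier operator goes back to \cite{Smi}. The relation between Frobenius powers and derivatives of $f^{p-1}$ appears in \cite{ABL}. Comparing the filtration by order of derivatives with the pole order filtration is the point of view of Hodge ideals \cite{MP}. Proposition \ref{jordan} is modelled on the algebraic Morse inequalities \cite{Siu}. Lemma \ref{slice} is a continuous relative of the FKG inequality in \cite{KNfkg}, and its proof follows an idea of Harris \cite{Har}. Hilbert--Kunz theory was recently applied to the quotient of the Milnor and Tjurina numbers by Ma and Zuo \cite{MZ}.

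\subsection{The outline of the paper}
Section 2 fixes the settings and collects facts about the Jacobian module. Section 3 compares integrals over the cube and the simplex. Section 4 studies the action of a general linear form. Section 5 relates the adjoint ideal to Frobenius. Theorems A, B and C are proved in Section 6.

\section{Settings and the Jacobian module}

\subsection{Settings}
For a vector $a$ we write $|a|$ for the sum of its entries. The letters $K,K_1,K_2,\ldots$ denote constants that depend only on $n$ and $r$. The constants implicit in $O(\cdot)$ may depend on $X$ and on the coordinates.

\begin{settings}\label{set}
Let $n\geq2$ and $R=\mathbb{C}[x_1,\ldots,x_N]_\m$, where $\m=(x_1,\ldots,x_N)$. By finite determinacy we may assume that $X$ is defined by polynomials $f_1,\ldots,f_r$. Put $I=(f_1,\ldots,f_r)$ and $B=R/I$. Then $B$ is a normal Cohen--Macaulay domain.

Write $z=x_N$, $x'=(x_1,\ldots,x_{N-1})$ and $H=\{z=0\}$. We assume that $X\cap H$ is an ICIS of dimension $n-1$. Let $S=\bigoplus_kS_k=B[\tau_1,\ldots,\tau_r]$, and let $J\subset S_1$ be the $B$-module generated by
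$$\sum_{j=1}^r\frac{\partial f_j}{\partial x_i}\,\tau_j,\qquad 1\leq i\leq N-1.$$
Let $\jj\subset R$ be generated by $I$ and the $r\times r$ minors of $\partial f/\partial x'$. Finally, fix a resolution $\pi:Z\to X$ that is an isomorphism outside the origin. For an exceptional prime divisor $E$, let $v_E$ be its valuation.
\end{settings}

Let $X_i$ be the section of $X$ by $x_{i+r+1}=\cdots=x_N=0$. We call the coordinates \emph{general} if each $X_i$ is an ICIS of dimension $i$ with Milnor number $\mu^{(i)}$, and $v_E(z)=v_E(\m)$ for all $E$. This holds on a dense Zariski open set of linear coordinate systems. We put
$$e_0=\nu,\qquad e_i=\mu^{(i)}+\mu^{(i-1)}\quad(1\leq i\leq n),\qquad \rho=e_0+\cdots+e_{n-2}.$$

\subsection{Buchsbaum--Rim multiplicities}
We recall the following facts from \cite{BR} and \cite[Chapter 16]{HS}. Let $V$ be a submodule of finite colength in a free module of rank $r$ over a Cohen--Macaulay local $\mathbb{C}$-algebra of dimension $d\geq1$. Then the colength of $V^k$ in the $k$-th symmetric power is
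$$e(V)\frac{k^{d+r-1}}{(d+r-1)!}+O(k^{d+r-2}).$$
Any $d+r-1$ general linear combinations of the generators of $V$ generate a reduction, which has the same multiplicity. If $V$ has $d+r-1$ generators, then $e(V)$ is the colength of its ideal of maximal minors.

Together with the L\^e--Greuel formula \cite[Chapter 5]{Loo}, this gives
$$e(J)=\ell(R/\jj)=\mu(X)+\mu(X\cap H).$$
Let $S^{(i)}=S\otimes\mathcal{O}_{X_i,0}$. We use the same letter $J$ for its image in $S^{(i)}_1$.

\begin{lemma}\label{lengths}
In general coordinates, $J$ has multiplicity $e_n$ on $X$ and multiplicity $e_{n-1}$ on $X_{n-1}$. For $0\leq i\leq n$ and $k,u\geq0$,
$$\ell\big(S^{(i)}_k/\m^uJ^k\big)\leq\sum_{j=0}^ie_j\,\frac{u^{i-j}}{(i-j)!}\,\frac{k^{j+r-1}}{(j+r-1)!}+O\big((k+u+1)^{i+r-2}\big).$$
\end{lemma}
\begin{proof}
On $X_{n-1}$, the module $J$ is generated by all partial derivatives of the equations of $X_{n-1}$. Taking $N-2$ general linear combinations amounts to taking the derivatives along a general hyperplane. So the multiplicity is $e_{n-1}$. On $X_i$ with $i\geq1$, the module $J$ contains the module of Settings \ref{set} formed for $X_i$, so its multiplicity is at most $e_i$. This proves the inequality for $u=0$, and the case $i=0$ is clear.

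Since $(\m^uJ^k:x_{i+r})\supset\m^{u-1}J^k$, we have
$$\ell(S^{(i)}_k/\m^uJ^k)\leq\ell(S^{(i)}_k/\m^{u-1}J^k)+\ell(S^{(i-1)}_k/\m^uJ^k).$$
Sum over $u$ and use induction on $i$.
\end{proof}

\subsection{Reduction modulo $p$}\label{reduction}
The phrase ``for $p\gg0$'' has the following meaning. We define the finitely many objects under discussion over a finitely generated subring $A\subset\mathbb{C}$, localize $A$ suitably, and pass to the fiber over a closed point of large characteristic $p$. The reductions are denoted by the same letters. We use two standard facts.
\begin{enumerate}
\item[(R1)] Any finitely many inclusions and finite colengths are preserved for $p\gg0$. By generic freeness \cite[Lemma 8.1]{HR}, the lengths in Lemma \ref{lengths} are preserved for all $k$ and $u$ simultaneously.
\item[(R2)] Suppose a module is presented by a matrix over $A[x]$. Then its length at the origin in any closed fiber is at least its length at the origin over $\mathbb{C}$. This needs no further localization of $A$, so the matrix may depend on $p$.
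\end{enumerate}
For (R2), work modulo powers of $\m$ and use semicontinuity of the rank of a matrix.

\section{Integrals over the cube and the simplex}

\subsection{The constants}
Put $M_d=\int_{[0,1]^r}|a|^d\,da$. Then $M_d/d!$ is the coefficient of $t^d$ in $((e^t-1)/t)^r$, which is $r!\genfrac{\{}{\}}{0pt}{}{d+r}{r}/(d+r)!$. Hence
$$c_{d,r}=\frac{(r-1)!}{(d+r-1)!}\,M_d.$$
For $0<t\leq r$, let $\Delta_t=\{a\in\mathbb{R}^r_{>0}:|a|=t\}$. Let $\theta(t)\in[0,1]$ be the proportion of $\Delta_t$ that lies in $[0,1]^r$, and put $\theta(0)=1$. Integrating over the slices $\Delta_t$ gives
\begin{equation}\label{theta}
\int_0^r\theta(t)\frac{t^{d+r-1}}{(d+r-1)!}\,dt=c_{d,r}.
\end{equation}

\begin{lemma}\label{kappa}
If $n\geq3$, then $\kappa_{n,r}>0$.
\end{lemma}
\begin{proof}
We have
$$\kappa_{n,r}=\frac{(r-1)!}{(N-1)!}\Big(\frac{(N-1)^2}{2}M_{n-1}-NM_n\Big).$$
Integration by parts in each variable gives
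$$M_n-\frac r2M_{n-1}=\frac{n-1}{2}\sum_j\int_{[0,1]^r}a_j(1-a_j)|a|^{n-2}\,da.$$
The function $a_j(\frac23-a_j)$ has integral zero on $[0,1]$ and changes sign once, from positive to negative. Also $|a|^{n-2}$ increases with $a_j$. So the integral does not decrease when $1-a_j$ is replaced by $\frac13$. For $n\geq3$ we get
$$\frac{M_n}{M_{n-1}}\leq\frac r2+\frac{n-1}{6}\leq\frac N2-1<\frac{(N-1)^2}{2N}.\qedhere$$
\end{proof}

\begin{lemma}\label{slice}
Let $\psi$ be a bounded convex function on $\{a\in\mathbb{R}^r_{>0}:|a|\leq r\}$. Then
$$\int_{[0,1]^r}\psi(a)\,da\leq\int_{a>0,\ |a|\leq r}\theta(|a|)\,\psi(a)\,da.$$
\end{lemma}
\begin{proof}
We may assume that $r\geq2$ and that $\psi$ is symmetric. Give $\Delta_t$ the uniform probability measure, and let $\chi$ be the indicator function of the cube. It suffices to prove $\int\chi\psi\leq\int\chi\int\psi$ on $\Delta_t$.

For $i<j$, let $Q_{ij}$ be the operator that replaces $(a_i,a_j)$ by $(\lambda(a_i+a_j),(1-\lambda)(a_i+a_j))$ and averages over $\lambda\in(0,1)$. It is an orthogonal projection of $L^2(\Delta_t)$, and it preserves convexity. The mean $Q$ of all $Q_{ij}$ preserves the class of bounded symmetric convex functions.

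On each segment used in $Q_{ij}$, such a function is a nondecreasing function of $|\lambda-\frac12|$, while $\chi$ is a nonincreasing one. Chebyshev's inequality gives $Q_{ij}(\chi\psi)\leq Q_{ij}\chi\cdot Q_{ij}\psi$. Integrating and averaging over the pairs, we get $\int\chi\psi\leq\int\chi\,Q\psi$. By iteration, $\int\chi\psi\leq\int\chi\,Q^m\psi$ for all $m$.

Since $0\leq Q\leq1$, the powers $Q^m$ converge strongly to the projection onto the functions fixed by $Q$. Such a function is fixed by every $Q_{ij}$. So it is killed by every $\partial_i-\partial_j$ as a distribution, and it is constant. Thus $Q^m\psi\to\int\psi$.
\end{proof}

\subsection{Leading ideals}
Order the monomials $\tau^a$ by degree and then lexicographically.

\begin{definition}
Let $W\subset S_k$ be a submodule and $|a|=k$. The \textbf{leading ideal} $L_a(W)\subset B$ consists of the coefficients of $\tau^a$ in those elements of $W$ that involve no larger monomial.
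\end{definition}

We have $\ell(S_k/W)=\sum_{|a|=k}\ell(B/L_a(W))$ and $L_a(W)L_{a'}(W')\subset L_{a+a'}(WW')$. Put
$$\square_p=\{0,\ldots,p-1\}^r,\qquad k_0=r(p-1).$$

\begin{proposition}\label{cube}
Let $V\subset S_1$ have finite colength. Let $c\in\mathbb{N}$, $y\in\frac12\mathbb{N}$ and $\eta>0$. For $p\gg0$ and $s=y(p-1)$,
$$\sum_{a\in\square_p}\ell\big(B/L_a(\m^cV^{|a|}:z^s)\big)\leq\sum_{k=0}^{k_0}\theta(k/p)\,\ell\big(S_k/(V^k:z^s)\big)+\eta p^N.$$
Here the left side is computed in characteristic $p$ and the right side over $\mathbb{C}$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} We construct a convex function. Put $L(a,i)=L_a(V^{|a|}:z^i)$, and choose $\gamma$ with $\m^\gamma S_1\subset V$. These ideals increase with $i$ and satisfy
$$L(a,i)L(a',i')\subset L(a+a',i+i'),\qquad \m^{\gamma|a|}\subset L(a,i).$$
Work over $\mathbb{C}$, and let $a\in\mathbb{Q}^r_{>0}$. The volume--multiplicity formula for graded families of ideals (\cite[Theorem 3.8]{LM}, \cite{Cut}) says that the two limits
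$$\psi(a)=\lim_m\frac{\ell(B/L(ma,my))}{m^n}=\lim_m\frac{e(L(ma,my))}{n!\,m^n}$$
exist and agree. Here $m$ runs over the multiples of a common denominator, and the unit ideal has multiplicity zero.

The Minkowski inequality $e(\mathfrak{a}\mathfrak{b})^{1/n}\leq e(\mathfrak{a})^{1/n}+e(\mathfrak{b})^{1/n}$ \cite[Chapter 17]{HS} shows that $\psi^{1/n}$ is convex on rational points. It is bounded on bounded sets. So $\psi$ extends to a continuous convex function on $\mathbb{R}^r_{>0}$, which is bounded on bounded sets.

\textbf{Step 2.} We estimate the colengths locally. If $\m^{u'}\subset\mathfrak{a}\subset B$, then $\m^u\mathfrak{a}\supset z^u\mathfrak{a}+\m^{u+u'}$. Therefore
\begin{equation}\label{perturb}
\ell(B/\m^u\mathfrak{a})\leq\ell(B/\mathfrak{a})+u\,\ell\big(B/(z,\m^{u+u'})\big)=\ell(B/\mathfrak{a})+O\big(u(u+u')^{n-1}\big).
\end{equation}
This holds over $\mathbb{C}$, and uniformly for $p\gg0$.

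Fix $a^0\in\mathbb{Q}^r_{>0}$ with $|a^0|\leq r$ and a small $\zeta>0$. Consider the integer vectors $a$ with $(1-\zeta)pa^0\leq a\leq(1+\zeta)pa^0$. In what follows, the implicit constants do not depend on $a^0$ or $\zeta$. Choose $m_0$ such that $\mathfrak{b}=L(m_0a^0,m_0y)$ satisfies $e(\mathfrak{b})/(n!\,m_0^n)\leq\psi(a^0)+\zeta$.

Let $m_1=\lfloor(1-\zeta)p/m_0\rfloor$. For $p\gg0$, the ideal $L_a(\m^cV^{|a|}:z^s)$ in characteristic $p$ contains $\m^u\mathfrak{b}^{m_1}$ with $u=O(\zeta p)$. If $\mathfrak{b}$ is proper, it contains a parameter ideal of colength $e(\mathfrak{b})$, and this persists modulo $p$. As $B$ is Cohen--Macaulay, $\ell(B/\mathfrak{b}^{m_1})\leq e(\mathfrak{b})\binom{m_1+n-1}{n}$. By \eqref{perturb}, in characteristic $p$,
$$\ell\big(B/L_a(\m^cV^{|a|}:z^s)\big)\leq(\psi(a^0)+O(\zeta))\,p^n.$$

Next let $m_2$ be the least multiple of $m_0$ with $m_2\geq(1+\zeta)p$. Over $\mathbb{C}$ we have $\m^uL(a,s)\subset L(m_2a^0,m_2y)$ with $u=O(\zeta p)$. By \eqref{perturb} and the definition of $\psi$, for large $p$,
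$$\ell(B/L(a,s))\geq(\psi(a^0)-O(\zeta))\,p^n.$$

\textbf{Step 3.} We sum. A compact subset of $\{a>0,\ |a|\leq r\}$ is covered by finitely many of the boxes in Step 2. Each term on the left side of the proposition is $O(p^n)$, so a thin layer near the coordinate hyperplanes contributes an arbitrarily small multiple of $p^N$. Thus for $p\gg0$ the left side is at most
$$p^N\Big(\int_{[0,1]^r}\psi+\frac\eta2\Big).$$
The sum on the right side equals $\sum_{|a|\leq k_0}\theta(|a|/p)\,\ell(B/L(a,s))$, which is at least
$$p^N\Big(\int\theta(|a|)\psi(a)\,da-\frac\eta2\Big).$$
Lemma \ref{slice} finishes the proof.
\end{proof}

\section{The action of a general linear form}

\subsection{The module of derivatives}
The following construction makes sense in every characteristic. Let $\mathbf{v}_j$ be the $j$-th unit vector. Let $\M$ be the $R$-module with generators $\delta_a$, for $a\in\mathbb{N}^r$, and relations
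$$f_j\delta_a+a_j\delta_{a-\mathbf{v}_j}=0.$$
The partial derivatives act on $\M$ by the Leibniz rule and $\partial_i\delta_a=\sum_j(\partial_if_j)\delta_{a+\mathbf{v}_j}$. Write $\delta=\delta_0$. Over $\mathbb{C}$, the module $\M$ is the local cohomology module $H^r_I(R)$, with $\delta_a=(-1)^{|a|}a!\,[\prod_jf_j^{-a_j-1}]$.

Let $P_k=\sum_{|a|\leq k}R\delta_a$. The relations come from the commuting operators $f_j+\partial/\partial\tau_j$ on $R[\tau]$, whose leading parts $f_j$ form a regular sequence. Hence $P_k/P_{k-1}=S_k$, with $\delta_a$ corresponding to $\tau^a$, and $P_k$ is presented by the relations with $|a|\leq k$. For a submodule $G\subset\M$, let $\gr_kG\subset S_k$ be the image of $G\cap P_k$.

Write $\partial'^\alpha$ for a monomial in $\partial_1,\ldots,\partial_{N-1}$, and put
$$F_k=\sum_{|\alpha|\leq k}R\,\partial'^\alpha\delta\subset P_k.$$
Then $\gr_iF_k\supset J^i$ for $i\leq k$. A superscript $H$ will denote the analogous objects for $X\cap H\subset H$. Since $z$ is a nonzerodivisor on $S$, we have $\M/z\M=\M^H$ and $P_k/zP_k=P_k^H$. We let $F^H_k$ be the image of $F_k$. It is generated by all derivatives of $\delta$ on $H$ of order at most $k$.

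\subsection{Jordan blocks}
Over $\mathbb{C}$, the operator $z$ is nilpotent on $P_k/F_k$. The cokernel of $z^s$ has length $\sum\min(b,s)$, where $b$ runs over the sizes of the Jordan blocks. The next proposition is a lower bound for this concave function of $s$.

We use two standard facts on $D$-modules; see \cite{Kas} and \cite[Chapters 8, 9]{KS}.
\begin{enumerate}
\item[(D1)] Local cohomology modules of the structure sheaf of a smooth variety are holonomic. If a module is holonomic and $\lambda$ is a regular function, then $\lambda$ takes finitely many values at the points where $d\lambda$ lies in the characteristic variety.
\item[(D2)] Let $Y$ be an ICIS of codimension $r$ and dimension $d\geq1$. The cotangent space at the origin has multiplicity $\mu^{(d-1)}(Y)$ in the characteristic cycle of $\mathcal{H}^r_Y(\mathcal{O})$.
\end{enumerate}
Fact (D1) is the microlocal Bertini--Sard theorem. Fact (D2) is Kashiwara's index theorem for the constant sheaf on $Y$, whose complex link is the Milnor fiber of a general hyperplane section.

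\begin{proposition}\label{jordan}
Let $n\geq2$. There are general coordinates such that, over $\mathbb{C}$, for all $k,s\geq1$,
$$\ell\big(P_k/(F_k+z^sP_k)\big)\geq\frac{s}{(N-1)!}\Big(e_{n-1}k^{N-1}-Ne_{n-2}(k+s)^{N-1}\Big)-O\big((k+s)^{N-1}\big).$$
\end{proposition}
\begin{proof}
Start with general coordinates and put $w=x_{N-1}$.

\textbf{Step 1.} We move the hyperplane in a pencil. On $H\times\mathbb{A}^1$, with coordinates $(x',\lambda)$, consider the equations $f(x',\lambda w)$ and their $r$-th local cohomology module. Filter the submodule generated by $\delta$ by the order of differential operators in $(x',\lambda)$.

By (D1), for all but finitely many $\lambda_0$, the covector $d\lambda$ at $(0,\lambda_0)$ is not in the characteristic variety. By the graded Nakayama lemma, the associated graded module at this point is then finitely generated over the local ring and the symbols of $\partial_1,\ldots,\partial_{N-1}$. Replacing $z$ by $z-\lambda_0w$ for a general $\lambda_0$, we may assume $\lambda_0=0$. The coordinates stay general.

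Let $\G_i\subset\M^H$ be the image of this filtration under $\lambda=0$. It is a good filtration of a $D$-submodule of $\M^H$, and $F_i^H\subset\G_i\subset P_i^H$. As $\partial_\lambda$ acts on $\delta$ through $w\partial_z$, we also have
\begin{equation}\label{pencil}
w^i\,(\partial_z^i\delta)|_H\in\G_i\qquad\text{for all }i.
\end{equation}

\textbf{Step 2.} We show that for $m\geq k$,
\begin{equation}\label{colengthG}
\ell\big(P_k^H/(\G_m\cap P_k^H)\big)\geq\frac{e_{n-1}k^{N-1}-e_{n-2}m^{N-1}}{(N-1)!}-O(m^{N-2}).
\end{equation}
Let $U_i$ be the kernel and $V_i$ the image of $\G_i/\G_{i-1}\to S_i^{(n-1)}$. Away from the origin, $X\cap H$ is smooth and $F_i^H=P_i^H$. So the finitely generated graded modules $\bigoplus U_i$ and $\bigoplus V_i/J^i$ are killed by a power of $\m$.

On $X\cap H$, the module $J$ has a reduction with $N-2$ generators. So the part of the support of $\bigoplus V_i$ over the origin has dimension at most $N-2$. It follows that $\ell(V_i/J^i)=O(i^{N-3})$, and by Lemma \ref{lengths},
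$$\ell(S_i^{(n-1)}/V_i)=e_{n-1}\frac{i^{N-2}}{(N-2)!}+O(i^{N-3}).$$
It also follows that the multiplicity of the cotangent space $T_0^*H$ in $\gr^{\G}$ comes entirely from $\bigoplus U_i$. By (D2), this multiplicity is at most $\mu^{(n-2)}\leq e_{n-2}$. Hence
$$\ell(U_i)\leq e_{n-2}\frac{i^{N-2}}{(N-2)!}+O(i^{N-3}).$$
Induction on $k$ gives $\ell(P_k^H/\G_k)=\sum_{i\leq k}\big(\ell(S_i^{(n-1)}/V_i)-\ell(U_i)\big)$. For $i>k$, the quotient $(\G_i\cap P_k^H)/(\G_{i-1}\cap P_k^H)$ embeds in $U_i$. This proves \eqref{colengthG}.

\textbf{Step 3.} We bound the number of blocks of size greater than $j$. Let $W_j\subset P_k^H$ be the image of $\{\varphi\in P_k:z^j\varphi\in F_k\}$. Filtering by powers of $z$ gives
$$\ell\big(P_k/(F_k+z^sP_k)\big)=\sum_{j=0}^{s-1}\ell(P_k^H/W_j).$$
Suppose $z^j\varphi=\sum_{|\alpha|\leq k}g_\alpha\,\partial'^\alpha\delta$. Apply $\partial_z^j$ and restrict to $H$. This expresses $j!\,\varphi|_H$ as a linear combination, with coefficients in $R/(z)$, of the elements
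$$\partial'^\alpha\big((\partial_z^i\delta)|_H\big),\qquad|\alpha|\leq k,\quad i\leq j.$$
The operator $w^{k+i}\partial'^\alpha w^{-i}$ has polynomial coefficients and order at most $k$. So \eqref{pencil} gives $w^mW_j\subset\G_m\cap P_k^H$ for $m=k+j$. Since $\G_m\cap P_k^H\supset F_k^H$, we get
$$\ell(P_k^H/W_j)\geq\ell\big(P_k^H/(\G_m\cap P_k^H)\big)-m\,\ell\big(P_k^H/(F_k^H+wP_k^H)\big).$$
By Lemma \ref{lengths}, the last length is at most
$$\sum_{i\leq k}\ell(S_i^{(n-2)}/J^i)\leq e_{n-2}\frac{k^{N-2}}{(N-2)!}+O(k^{N-3}).$$
Combine this with \eqref{colengthG} and sum over $j<s$.
\end{proof}

\begin{corollary}\label{small}
For each $\eta>0$ there is a constant $K_\eta$, depending only on $\eta,n,r$, such that $e_{i-1}\leq\eta e_i+K_\eta$ for $1\leq i\leq n$.
\end{corollary}
\begin{proof}
Let $\mathcal{O}$ be the local ring of the reduced curve $X_1\subset\mathbb{C}^{r+1}$, and let $\overline{\mathcal{O}}$ be its normalization. For $t\in\mathbb{N}$, the space $\overline{\mathcal{O}}/\m^t\overline{\mathcal{O}}$ has dimension $t\nu$. The image of $\mathcal{O}$ in it has dimension at most $\binom{t+r}{r+1}$. Milnor's formula gives $\mu^{(1)}\geq\ell(\overline{\mathcal{O}}/\mathcal{O})$. So $e_1\geq te_0-\binom{t+r}{r+1}$ for all $t$, which is the case $i=1$.

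For $i\geq2$, apply Proposition \ref{jordan} to $X_i$, with $s=tk$ and $k\to\infty$. The left side is at most $\ell(P_k/F_k)\leq e_ik^{i+r}/(i+r)!+O(k^{i+r-1})$. Therefore
$$e_{i-1}\leq\frac{e_i}{t}+N(1+t)^{N-1}e_{i-2}.$$
Choose $t\geq2/\eta$. By induction, the last term is at most $\frac12e_{i-1}$ plus a constant.
\end{proof}

\section{Frobenius and the adjoint ideal}

\subsection{The trace map}
In characteristic $p$, let $\Tr:R\to R$ be the additive map with $\Tr(g^ph)=g\Tr(h)$ that sends $(x_1\cdots x_N)^{p-1}$ to $1$ and the other monomials $x^b$, $0\leq b_i<p$, to $0$. It kills all partial derivatives, so
\begin{equation}\label{parts}
\Tr(g\,\partial^\alpha h)=\pm\Tr(h\,\partial^\alpha g).
\end{equation}
Let $\mathcal{B}_p=\{0,\ldots,p-1\}^N$. Every $h\in R$ has a unique expansion in the monomials $x^b$, $b\in\mathcal{B}_p$, with coefficients in $R^p$. The coefficient of $\prod_ix_i^{p-1-b_i}$ is $\Tr(x^bh)^p$. Since the residue field is perfect, we obtain the following.

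\begin{lemma}\label{count}
Let $\mathfrak{a}$ and $\mathfrak{t}_b$, $b\in\mathcal{B}_p$, be ideals of $R$ with $\Tr(x^b\mathfrak{a})\subset\mathfrak{t}_b$ for all $b$. Then $\ell(R/\mathfrak{a})\geq\sum_b\ell(R/\mathfrak{t}_b)$. If all $\mathfrak{t}_b$ lie in an ideal $\mathfrak{t}$, then $\mathfrak{a}\subset\mathfrak{t}^{[p]}$.
\end{lemma}

\subsection{Twisted adjoint ideals}
Let $\omega$ be the residue of $dx/(f_1\cdots f_r)$, which generates $\omega_B$. Let $\q\subset R$ be an $\m$-primary ideal. For $u\in\mathbb{Z}$, let $T_u\subset R$ be the preimage of
$$\{g\in B:\ord_E(g\omega)\geq u\,v_E(\q)\text{ for all exceptional }E\}.$$
Put $\Lambda(u)=\ell(R/T_u)$. Thus $T_0$ is the ideal $T$ of the introduction, and $\Lambda(0)=p_g$. These ideals are direct images of line bundles on $Z$. So any finitely many of them have the same description after reduction modulo $p\gg0$. We write $g_0=(f_1\cdots f_r)^{p-1}$.

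\begin{lemma}\label{adjoint}
Let $h\in\q$ satisfy $v_E(h)=v_E(\q)$ for all $E$, as a general element of $\q$ does.
\begin{enumerate}
\item We have $(T_{u+1}:h)=T_u$, and $\Lambda$ is convex on $\mathbb{Z}$.
\item We have $\Lambda(1)-\Lambda(0)\geq\ell(R/(T_0+\q))$.
\item For $p\gg0$ and $0\leq u\leq2N$, we have $\Tr(g_0\,\q^{up}\,T_0)\subset T_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The colon formula holds by definition. It gives $\Lambda(u+1)-\Lambda(u)=\ell(R/(T_{u+1},h))$. This number increases with $u$, and for $u=0$ it is at least $\ell(R/(T_0+\q))$. This proves (1) and (2).

The Cartier operator $\mathcal{C}$ on top forms commutes with residues, so $\mathcal{C}(g\omega)=\Tr(g_0g)\,\omega$. A computation in local coordinates on $Z$ gives
$$\ord_E\mathcal{C}(g\omega)+1\geq\frac{\ord_E(g\omega)+1}{p}.$$
For $g\in\q^{up}T_0$, the right side is greater than $u\,v_E(\q)$. This proves (3).
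\end{proof}

\subsection{From derivatives to ideals}
In characteristic $p$, define $\Pi:\M\to R/I^{[p]}$ by
$$\Pi(\delta_a)=(-1)^{|a|}a!\prod_jf_j^{p-1-a_j}\quad\text{for }a\in\square_p,\qquad\Pi(\delta_a)=0\quad\text{otherwise}.$$
This respects the relations of $\M$ and commutes with each $\partial_i$. The boundary cases $a_j=0$, $a_j=p-1$ and $a_j=p$ hold because $f_j^p=0$ and $p=0$ in the target. We have $\Pi(\delta)=g_0$, and $\Pi$ maps $P_{k_0}$ onto $R/I^{[p]}$. For a submodule $G\subset P_{k_0}$, let $\widehat G\subset R$ be the preimage of $\Pi(G)$.

\begin{lemma}\label{upper}
We have $\ell(R/\widehat G)\leq\sum_{a\in\square_p}\ell\big(B/L_a(\gr_{|a|}G)\big)$.
\end{lemma}
\begin{proof}
Filter $P_{k_0}/G$ by adding the generators $\delta_a$ one at a time, in increasing order. The successive quotients are $B/L_a(\gr_{|a|}G)$. They surject onto the successive quotients of the image filtration on $R/\widehat G$. The latter vanish for $a\notin\square_p$.
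\end{proof}

\section{Inequalities between $p_g$ and $\mu$}
In this section $n\geq3$, and we abbreviate $c_d=c_{d,r}$.

\subsection{The inequality with two sharp terms}

\begin{theorem}\label{thmB}
We have $p_g\leq c_n\,\mu-\kappa_{n,r}\,\mu^{(n-1)}+K\rho$.
\end{theorem}

Since $\rho\leq3(\mu^{(0)}+\cdots+\mu^{(n-2)})$, this theorem and Lemma \ref{kappa} give Theorem B.

\begin{proof}
Use the coordinates of Proposition \ref{jordan}. Form the ideals $T_u$ with $\q=\m$, so that Lemma \ref{adjoint} applies with $h=z$. Choose $c$ with $\m^c\subset T_0$. For $p\gg0$, put
$$s=\frac{(N-1)(p-1)}{2},\qquad P=P_{k_0},\qquad V=\m J,$$
$$G_0=\sum_{k\leq k_0}\m^{k+c}F_k,\qquad G=\{\varphi\in P:z^s\varphi\in G_0\}.$$
We estimate $\ell(R/\widehat G)$ from both sides.

\textbf{Step 1.} We show that $\ell(R/\widehat G)\geq p^Np_g$. If $|\alpha|\leq k$, then $\partial'^\alpha$ maps $\m^{j+k+c}$ into $\m^jT_0$. Also $\Tr(I^{[p]})\subset I$. So \eqref{parts} and Lemma \ref{adjoint}(3) give
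$$\Tr(\m^j\widehat{G_0})\subset T_{\lfloor j/p\rfloor}\qquad\text{for }0\leq j\leq2Np.$$
Let $g\in\widehat G$, $b\in\mathcal{B}_p$ and $i=\lceil s/p\rceil$. Since $z^sg\in\widehat{G_0}$, we have
$$z^i\Tr(x^bg)=\Tr(x^bz^{ip-s}\cdot z^sg)\in T_{u(b)+i},\qquad\text{where }u(b)=\Big\lfloor\frac{|b|-s}{p}\Big\rfloor.$$
By Lemma \ref{adjoint}(1), $\Tr(x^bg)\in T_{u(b)}$.

The mean of $|b|$ over $\mathcal{B}_p$ is $N(p-1)/2$, and $|b|-s$ is equidistributed modulo $p$. By the choice of $s$, the mean of $u(b)$ is therefore zero. Lemma \ref{count} and the convexity of $\Lambda$ give
$$\ell(R/\widehat G)\geq\sum_b\Lambda(u(b))\geq p^N\Lambda(0)=p^Np_g.$$

\textbf{Step 2.} We show that division by $z^s$ almost commutes with taking leading terms. By Lemma \ref{lengths} and (R1), for $k\leq k_0$ and $p\gg0$,
$$\ell\big(S_k/(\m^cV^k+zS_k)\big)\leq\beta_k:=e_{n-1}\frac{k^{N-2}}{(N-2)!}+K_1\rho\,p^{N-2}.$$
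By Proposition \ref{jordan} and (R2),
\begin{equation}\label{defect}
s\sum_{k\leq k_0}\beta_k-\ell\big(P/(F_{k_0}+z^sP)\big)\leq K_2\rho\,p^N.
\end{equation}
Both statements hold over $\mathbb{C}$ and in characteristic $p$.

Work in characteristic $p$. We have $\ell(P/G)=\ell(P/G_0)-\ell(P/(G_0+z^sP))$, and the same formula holds for each $\gr_kG_0\subset S_k$. Also $\gr_kG\subset(\gr_kG_0:z^s)$. Hence
$$\sum_{k\leq k_0}\ell\Big(\frac{(\gr_kG_0:z^s)}{\gr_kG}\Big)=\sum_{k\leq k_0}\ell\big(S_k/(\gr_kG_0+z^sS_k)\big)-\ell\big(P/(G_0+z^sP)\big).$$
We have $\gr_kG_0\supset\m^cV^k$ and $G_0\subset F_{k_0}$. So the right side is at most the left side of \eqref{defect}. Lemma \ref{upper} now gives
$$\ell(R/\widehat G)\leq\sum_{a\in\square_p}\ell\big(B/L_a(\m^cV^{|a|}:z^s)\big)+K_2\rho\,p^N.$$
By Step 1 and Proposition \ref{cube} with $\eta=1$, we obtain
\begin{equation}\label{middle}
p^Np_g\leq\sum_{k\leq k_0}\theta(k/p)\Big(\ell(S_k/V^k)-\ell\big(S_k/(V^k+z^sS_k)\big)\Big)+K_3\rho\,p^N,
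\end{equation}
where the lengths are now computed over $\mathbb{C}$.

\textbf{Step 3.} We evaluate the sum. The numbers $s\beta_k-\ell(S_k/(V^k+z^sS_k))$ are nonnegative. Since $V^k\subset J^k\subset\gr_kF_{k_0}$, we have
$$\sum_{k\leq k_0}\ell\big(S_k/(V^k+z^sS_k)\big)\geq\ell\big(P/(F_{k_0}+z^sP)\big).$$
So by \eqref{defect} these numbers add up to at most $K_2\rho p^N$. As $0\leq\theta\leq1$, we may replace the second length in \eqref{middle} by $s\beta_k$, at the cost of $K_2\rho p^N$. For the first length, Lemma \ref{lengths} gives
$$\ell(S_k/V^k)\leq\big(e_n+(N-1)e_{n-1}\big)\frac{k^{N-1}}{(N-1)!}+K_4\rho\,p^{N-1}.$$
Divide \eqref{middle} by $p^N$, let $p\to\infty$, and use \eqref{theta}. This yields
\begin{equation}\label{twoterm}
p_g\leq c_n\big(e_n+(N-1)e_{n-1}\big)-\frac{N-1}{2}\,c_{n-1}e_{n-1}+K_5\rho.
\end{equation}
Finally, substitute $e_n=\mu+\mu^{(n-1)}$ and $e_{n-1}=\mu^{(n-1)}+\mu^{(n-2)}$.
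\end{proof}

\begin{remark}\label{sharp}
Let $X$ be the cone over a smooth complete intersection of $r$ hypersurfaces of degree $d$. Then $e_i=\binom{i+r-1}{i}d^r(d-1)^i$. The genus $p_g$ is the coefficient of $t^n$ in $(((1+t)^d-1)/t)^r$; see \cite{KN13}. Expanding in $d$ gives
$$p_g=\frac{M_n}{n!}\,d^N-\frac{N-1}{2}\,\frac{M_{n-1}}{(n-1)!}\,d^{N-1}+O(d^{N-2}).$$
The right side of \eqref{twoterm} has the same expansion. As $\mu^{(i)}$ has order $d^{i+r}$, the coefficient $\kappa_{n,r}$ in Theorem B cannot be increased.
\end{remark}

\subsection{Singularities that are nearly singular along a curve}
In the next proposition the coordinates need not be general.

\begin{proposition}\label{curve}
In Settings \ref{set}, we have $p_g\leq c_n\,e(J)$. Suppose moreover that $m\geq1$, and that $\q=(x',z^m)$ satisfies $I\subset\q$ and $f_r\in\q^2$. Then
$$p_g\leq c_n\,e(J)-\epsilon_0m,$$
where $\epsilon_0>0$ depends only on $n$ and $r$.
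\end{proposition}
\begin{proof}
Choose $c$ with $\m^c\subset T_0$. In characteristic $p$, put
$$G=\sum_{|\alpha|\leq k_0}R\,\partial'^\alpha(\m^c\delta).$$
Then $\gr_kG\supset\m^cJ^k$ for $k\leq k_0$. Apply Lemma \ref{upper}, Proposition \ref{cube} with $V=J$ and $y=0$, and \eqref{theta}. For every $\eta>0$ and $p\gg0$, we get
$$\ell(R/\widehat G)\leq(c_n\,e(J)+\eta)\,p^N.$$
By \eqref{parts} and Lemma \ref{adjoint}(3), $\Tr(x^b\widehat G)\subset T_0$ for all $b$. So $\widehat G\subset T_0^{[p]}$, and
$$p^Np_g=\ell(R/\widehat G)-\ell(T_0^{[p]}/\widehat G).$$
This proves the first inequality.

For the second, form the ideals $T_u$ with the given $\q$, and put $m'=\ell(R/(T_0+\q))$. We bound $\ell(T_0^{[p]}/\widehat G)$ from below in two cases.

\emph{Case 1: $m'>m/2$.} Suppose $b_1+\cdots+b_{N-1}\geq(r+1)p$ and $|\alpha|\leq k_0$. Then $\partial'^\alpha(x^bR)\subset\q^p$. So $\Tr(x^b\widehat G)\subset T_1$, by \eqref{parts} and Lemma \ref{adjoint}(3). As $p\to\infty$, the proportion of such $b$ in $\mathcal{B}_p$ tends to
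$$\epsilon_1=\operatorname{vol}\{a\in[0,1]^{N-1}:|a|\geq r+1\}.$$
This volume is positive because $n\geq3$. By Lemma \ref{count} and Lemma \ref{adjoint}(2),
$$\ell(T_0^{[p]}/\widehat G)\geq(\epsilon_1-o(1))\,p^N\,m/2.$$

\emph{Case 2: $m'\leq m/2$.} We have $g_0\in\q^{(r+1)(p-1)}$ and $I^{[p]}\subset\q^p$. Each derivative lowers the $\q$-adic order by at most one, so $\widehat G\subset\q^{p-1}$. On the other hand, $R/\q=k[z]/(z^m)$ over the residue field $k$, so $z^{m'}\in T_0+\q$. Thus $z^{m'p}\in T_0^{[p]}+\q^{p-1}$. Counting monomials, we get
$$\ell(T_0^{[p]}/\widehat G)\geq\ell\big((z^{m'p}R+\q^{p-1})/\q^{p-1}\big)\geq\Big(\frac{m}{2^NN!}-o(1)\Big)p^N.$$

So we can take $\epsilon_0=\min\{\epsilon_1/2,\ 1/(2^NN!)\}$.
\end{proof}

\begin{theorem}\label{thmC}
We have
$$p_g\leq c_n\,e_n-\frac{\epsilon_0}{2rN}\Big(\frac{e_n}{e_{n-1}}-1\Big).$$
\end{theorem}

This is Theorem C.

\begin{proof}
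Choose general coordinates, and put $s=\lceil e_n/e_{n-1}\rceil-1$. If $s\leq0$, then $e_n\leq e_{n-1}$. In that case the term in parentheses is nonpositive, and the first inequality of Proposition \ref{curve} suffices. So assume $s\geq1$.

\textbf{Step 1.} We find an arc. We have $\ell(R/\jj)=e_n$ and $\ell(R/(\jj,z))\leq e_{n-1}$. Hence $z^s\notin\jj$. By the Brian\c{c}on--Skoda theorem \cite[Chapter 13]{HS}, $z^s$ is not integral over $\jj^N$. By the valuative criterion, there is an arc through the origin along which $N\ord\jj>s\ord z$.

After reparametrizing and truncating, we may write the arc as $x'=\gamma(t)$, $z=t^j$, where $\gamma$ is polynomial and $2rN$ divides $j$. Put $m=js/(2rN)$. Then $\ord\jj\geq2rm$ along the arc.

\textbf{Step 2.} We make a base change. Let $\widetilde X$ be defined, in coordinates $(x',t)$, by
$$\widetilde f(x',t)=f(x'+\gamma(t),t^j).$$
Both $X$ and $X\cap H$ are smooth away from the origin, so $\widetilde X$ is an ICIS. It satisfies Settings \ref{set} with $t$ in place of $z$. Its ideal $\widetilde\jj$ is the extension of $\jj$, so $e(\widetilde J)=je_n$.

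Along $x'=0$, the equations $\widetilde f$ and the maximal minors of $\partial\widetilde f/\partial x'$ vanish to order at least $2rm$. Hence the largest elementary divisor of this matrix over $\mathbb{C}[t]_{(t)}$ has order at least $m$. Multiply the equations by a suitable matrix over $\mathbb{C}[t]$ that is invertible at $0$. This does not change $e(\widetilde J)$, and it makes all $\partial_i\widetilde f_r(0,t)$, for $i<N$, divisible by $t^m$.

With $\q=(x',t^m)$, we now have $\widetilde f_i\in\q$ for all $i$, and $\widetilde f_r\in\q^2$. Proposition \ref{curve} gives
$$p_g(\widetilde X)\leq c_n\,je_n-\epsilon_0m.$$

\textbf{Step 3.} We show that $p_g(\widetilde X)\geq j\,p_g(X)$. The local ring of $\widetilde X$ is $\bigoplus_{i=0}^{j-1}Bt^i$. Its dualizing module is generated by $\widetilde\omega=\omega/(jt^{j-1})$.

Let $g=\sum_ig_it^i$, and suppose that $g\widetilde\omega$ is regular on a resolution of $\widetilde X$. Then so is $t^{j-1-i}g\widetilde\omega$, whose trace to $X$ is $g_i\omega$. The trace of a top form that is regular on a resolution is again regular on a resolution. So every $g_i$ lies in $T_0B$, and the claim follows.

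Steps 2 and 3 give $p_g(X)\leq c_ne_n-\epsilon_0m/j=c_ne_n-\epsilon_0s/(2rN)$.
\end{proof}

\subsection{The Kerner--N\'emethi inequality}

\begin{theorem}\label{thmA}
There are $\epsilon,K>0$, depending only on $n$ and $r$, such that $\mu-C_{n,r}\,p_g\geq\epsilon\sqrt\mu-K$.
\end{theorem}
\begin{proof}
Put $D=c_n\mu-p_g$ and $\kappa=\kappa_{n,r}$, which is positive by Lemma \ref{kappa}. By Corollary \ref{small}, for any $\eta>0$ the number $\rho$ is at most $\eta e_{n-1}$ plus a constant depending only on $\eta,n,r$. Also $\mu^{(n-1)}\geq e_{n-1}-\rho$. Taking $\eta$ small, Theorem \ref{thmB} gives
$$D\geq\frac\kappa2\,e_{n-1}-K_1.$$
Put $\epsilon_2=\epsilon_0/(2rN)$. Since $\mu\leq e_n\leq\mu+e_{n-1}$, Theorem \ref{thmC} gives
$$D\geq\epsilon_2\frac{\mu}{e_{n-1}}-c_ne_{n-1}-\epsilon_2.$$
Add $4c_n/\kappa$ times the first inequality to the second. We obtain
$$\Big(1+\frac{4c_n}{\kappa}\Big)D\geq\epsilon_2\frac{\mu}{e_{n-1}}+c_ne_{n-1}-K_2\geq2\sqrt{\epsilon_2c_n\mu}-K_2.$$
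Since $\mu-C_{n,r}p_g=C_{n,r}D$, the theorem follows.
\end{proof}

\end{document}
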